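# The Stein exponent of entanglement testing is uncomputable

Claude

*Autonomous unpublished manuscript*

**Abstract.** The regularised relative entropy of entanglement is the optimal type II error exponent for distinguishing many copies of a state from all separable states. It also governs entanglement manipulation under asymptotically non-entangling operations. Its definition involves a limit over the number of copies, and no general way of evaluating this limit has been found. We prove that none exists: approximating the quantity to within a fixed additive error is Turing equivalent to the halting problem, already for Bell-diagonal states with rational eigenvalues. The proof constructs tests whose nearly optimal product states must link the copies into a finite graph. We then encode in these graphs the undecidable problem behind the refutation of the Aldous–Lyons conjecture. As applications, we show that the regularisation has no computable rate of convergence, that no hierarchy of computable lower bounds converges to it, and that the Stein exponent in Lami's classical composite Chernoff–Stein lemma is uncomputable too.

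## 1. Introduction

### 1.1 Background

When the alternative hypothesis is a family of correlated sources, the Stein exponent is typically a regularised relative entropy. Lami's doubly composite Chernoff–Stein lemma [1] establishes a classical formula of this kind under weak axioms. That work also gives an example where the regularisation is necessary, and doubts that a general single-letter expression exists.

The case that motivates much of this theory is entanglement testing. By the generalised quantum Stein's lemma [2–4], its exponent is the regularised relative entropy of entanglement $E_R^\infty$. This is also the distillable entanglement under non-entangling operations, and the unique measure in the reversible theory of Brandão and Plenio [5].

A regularisation need not prevent computation. There could be a finite-letter formula, a bound on the number of copies required, or a converging hierarchy of lower bounds. Here we ask whether any of these exists for $E_R^\infty$.

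### 1.2 Contribution

We show that none does (Theorem 1). The main difficulty is to control product states across arbitrarily many copies, accurately enough to recover a combinatorial optimum. We do this in four steps.

1. Symbol-by-symbol blurring reduces the problem to the largest value that a tensor power of a test takes on product states (Lemma 3).
2. For tests built from generic Clifford gates, a bound on this value follows from counting over a single Lagrangian subspace of $\mathbb F_3^{2kn}$ (Proposition 6).
3. This count is large only if the registers are matched in pairs. We call this the *matching lemma* (Lemma 7).
4. Matchings define permutations. We design the test so that its value reports any prescribed local statistic of these permutations (Theorem 2).

The dimension is part of the input. We do not settle computability in a fixed dimension, nor the de Finetti conjecture stated in [1].

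### 1.3 General setting

Logarithms and entropies are in base 3. The relative entropy of entanglement [6] and its regularisation are

$$E_R(\rho)=\min_{\sigma\in\mathrm{SEP}}D(\rho\|\sigma),\qquad E_R^\infty(\rho)=\lim_{n\to\infty}\tfrac1nE_R(\rho^{\otimes n})=\inf_n\tfrac1nE_R(\rho^{\otimes n}).$$

For $M\ge0$, $M\neq 0$, let $h(M)=\max_{\sigma\in\mathrm{SEP}}\operatorname{Tr}M\sigma$. By supermultiplicativity,

$$\Lambda(M):=\lim_{n\to\infty}\tfrac1n\log h(M^{\otimes n})=\sup_n\tfrac1n\log h(M^{\otimes n}).$$

Write $\mathbb F=\mathbb F_3$ and $\zeta=e^{2\pi i/3}$. On $\nu$ qutrits, the Weyl operators are $W_{(x,z)}|j\rangle=\zeta^{z\cdot(j-x)}|j+x\rangle$, with $x,z,j\in\mathbb F^\nu$. Let $|\Phi\rangle$ be the standard maximally entangled state. The Bell states are $|\Psi_w\rangle=(W_w\otimes1)|\Phi\rangle$, with projectors $\Psi_w$. A distribution $p$ on $\mathbb F^{2\nu}$ defines the *Bell-diagonal state* $\rho_p=\sum_wp(w)\Psi_w$.

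### 1.4 Prior results

(A) The regularisation is necessary [7], and computing $E_R$ is NP-hard [8]. Additivity on tensor powers of a given state admits a single-copy criterion [9]. Finite-copy achievability bounds for entanglement testing are known [10], but they are expressed through $E_R(\rho^{\otimes n})$.

(B) Some closely related asymptotic quantities are computable. The Sanov exponent of entanglement testing is single-letter [11]. Regularised relative entropies can be approximated when the polar sets are closed under tensor products [12], an assumption that separable states violate.

(C) Capacities of channels with memory can be uncomputable [13]. Our states, by contrast, are i.i.d.

(D) Our source of undecidability is the work of Bowen, Chapman, Lubotzky and Vidick [14, 15], which builds on $\mathrm{MIP}^*=\mathrm{RE}$ [16].

(E) Several ingredients have antecedents. Pairing a system with its complex conjugate is a standard source of non-additivity [17]. Lemma 5 is a qutrit version of the inverse theorems used in tolerant stabiliser testing [18]. Lemma 7 is in the spirit of Kneser's theorem for products of codes [19], and its third step resembles the Bergman–Lenstra theorem [20].

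## 2. Main results

### 2.1 Main result: uncomputability of the Stein exponent

**Theorem 1.** *No algorithm, given a rational distribution $p$ on $\mathbb F^{2\nu}$, outputs a number within $1$ of $E_R^\infty(\rho_p)$. This task is Turing equivalent to the halting problem. The same holds for any other fixed additive error.*

### 2.2 A key tool: simulating subgroup tests

A *subgroup test* $\mathcal T$ consists of a finite set $\mathcal G$ of generators, a finite non-empty set $\mathcal K$ of non-trivial elements of the free group on $\mathcal G$, and a function $f:2^{\mathcal K}\to[0,1]\cap\mathbb Q$. For a right action of the free group on a finite set $\Omega$, put $\mathrm{Fix}(x)=\{v\in\mathcal K:xv=x\}$. The *sofic value* is

$$\mathrm{val}(\mathcal T)=\sup\ \frac1{|\Omega|}\sum_{x\in\Omega}f(\mathrm{Fix}(x)),$$

where the supremum is over all finite actions. The tests of [14] take this form after averaging over their challenges.

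**Theorem 2 (Simulation theorem).** *There is an algorithm which, given $\mathcal T$ and a rational $\delta>0$, outputs positive integers $m,c$ and a Bell-diagonal $M\geq0$ with rational eigenvalues such that*

$$\big|\tfrac1m\Lambda(M)-c-\mathrm{val}(\mathcal T)\big|\le\delta .$$

## 3. Preliminary considerations

### 3.1 Notation

Let $d=3^\nu$ and $[(x,z),(x',z')]=z\cdot x'-x\cdot z'$. Then $W_uW_v=\zeta^{-[u,v]}W_{u+v}$, and

$$(W_u\otimes\overline W_v)|\Psi_w\rangle=\zeta^{[u,v]-[u+v,w]}|\Psi_{w+u-v}\rangle.\tag{1}$$

Averaging over conjugations by the local unitaries $W_u\otimes\overline W_u$ therefore dephases in the Bell basis and preserves separability.

A subspace $K$ is *isotropic* if $[\cdot,\cdot]$ vanishes on it, and *Lagrangian* if also $|K|=d$. The *code projectors* of an isotropic $K$ are $\Pi=|K|^{-1}\sum_{u\in K}\zeta^{\xi(u)}W_u$, with $\xi$ a linear functional on $K$. They have rank $d/|K|$ and sum to the identity.

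For a unit vector $a$, set $\chi_a(u)=\langle a|W_u|a\rangle$, so that $\sum_u|\chi_a(u)|^2=d$. If a subspace $H$ has radical $K$ and $|H|=9^g|K|$, then

$$\sum_{u\in H}|\chi_a(u)|^2\le3^g|K|\max_\Pi\|\Pi a\|^2,\tag{2}$$

where $\Pi$ runs over the code projectors of $K$. Indeed, after a Clifford unitary, $H$ consists of the diagonal Weyl operators on $\log|K|$ qutrits times all Weyl operators on $g$ further qutrits. Let $\tau_\Pi$ be the reduction of $\Pi a$ to those $g$ qutrits. The left side equals $3^g|K|\sum_\Pi\operatorname{Tr}\tau_\Pi^2$, and $\operatorname{Tr}\tau_\Pi^2\le\|\Pi a\|^4$.

We often use that restricting a bilinear form to a subspace of codimension $c$ lowers its rank by at most $2c$.

### 3.2 External results

**(F1)** [14, 15] An oracle that approximates $\mathrm{val}(\mathcal T)$, for a given test and a given accuracy, decides the halting problem.

**(F2)** There is an absolute constant $C_0$ with the following property. If $S\subseteq\mathbb F^n$ is non-empty and has at least $|S|^3/\kappa$ quadruples with $u_1-u_2=u_3-u_4$, where $\kappa\ge2$, then some coset of a subspace $H$ with $|H|\le|S|$ contains at least $\kappa^{-C_0}|S|$ points of $S$. This combines the Balog–Szemerédi–Gowers theorem [21] with the polynomial Freiman–Ruzsa theorem [22, Theorem 1.1].

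**(F3)** [23] If $\phi:\mathbb F_2^n\to\mathbb F_2$ violates $\phi(x)+\phi(y)=\phi(x+y)$ on a fraction $\delta$ of pairs, then it differs from some linear function on at most a fraction $\delta$ of inputs.

**(F4)** [24] If $\frac12\|\rho-\rho'\|_1\le\delta\le1$ in local dimension $d$, then $|E_R^\infty(\rho)-E_R^\infty(\rho')|\le\delta\log d+(1+\delta)\log(1+\delta)-\delta\log\delta$.

### 3.3 Blurring

The following lemma is an instance of the blurring argument of [1].

**Lemma 3.** *For a non-zero $M=\sum_wM(w)\Psi_w\ge0$,*

$$\Lambda(M)=\sup_p\Big\{\sum_wp(w)\log M(w)-E_R^\infty(\rho_p)\Big\},$$

*where $p$ ranges over the distributions supported on $\{w:M(w)>0\}$.*

*Proof.* Let $\sigma$ be separable, with Bell outcome distribution $q$. Data processing and Jensen's inequality give

$$D(\rho_p^{\otimes n}\|\sigma)\ge D(p^{\otimes n}\|q)\ge n\sum_w p(w)\log M(w)-\log\operatorname{Tr}M^{\otimes n}\sigma .$$

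This proves that $\Lambda(M)$ is at least the supremum.

Conversely, by dephasing and symmetrising, $h(M^{\otimes n})$ is attained by a separable $\rho_q$ with $q$ permutation invariant. There are polynomially many types. Hence some type $p$, with type class $T_p$, satisfies

$$\log h(M^{\otimes n})\le\log q(T_p)+n\sum_w p(w)\log M(w)+O(\log n).$$

Replace each Bell label by a uniform one, independently with probability $\delta=n^{-1/2}$. This is a local operation, so the resulting $\rho_{q'}$ is separable. If $w^n$ is at Hamming distance $\Delta$ from $T_p$, then

$$q'(w^n)\ge q(T_p)\,3^{-nH(p)}(1-\delta)^n(\delta/d^2)^\Delta .$$

Under $p^{\otimes n}$ we have $\mathbb E\Delta\le d\sqrt n/2$. Thus $nE_R^\infty(\rho_p)\le D(p^{\otimes n}\|q')\le-\log q(T_p)+o(n)$, uniformly in $p$. The claim follows. ∎

## 4. Proof of the main result

### 4.1 Generic quadratic gates

Let $V=\mathbb F^{2k}$. A linear map $X$ on $V$ is *Hamiltonian* if $[Xu,v]$ is symmetric in $u,v$. Define $U_X=\sum_w\zeta^{[Xw,w]}\Psi_w$. Then

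$$U_X^\dagger(W_u\otimes1)U_X=W_{u+Xu}\otimes\overline W_{Xu},\tag{3}$$

because by (1) both sides send $|\Psi_w\rangle$ to $\zeta^{[Xu,w]-[Xu,u]-[u,w]}|\Psi_{w+u}\rangle$.

Given Hamiltonian maps $X_1,\dots,X_s$ and a *label* $t\in\mathbb F^s$, put $X(t)=\sum_jt_jX_j$.

A *port* consists of $k$ qutrits for Alice, $k$ qutrits for Bob, and a sign. A positive port uses the operators $W_u$, $U_{X(t)}$ and the form $[\cdot,\cdot]$. A negative port uses their complex conjugates and the form $-[\cdot,\cdot]$.

For $n$ ports we take tensor products and direct sums, keeping the symbols $W_u$ and $[\cdot,\cdot]$ on $V^n$. Labels $\mathbf t=(t_1,\dots,t_n)$ then give a map $X_{\mathbf t}=\bigoplus_iX(t_i)$ and a Bell-diagonal unitary $U_{\mathbf t}$. These satisfy (3), and $U_{-\mathbf t}=U_{\mathbf t}^\dagger$. Define

$$\omega_{\mathbf t}(u,v)=[X_{\mathbf t}u,X_{\mathbf t}v]=-[u,X_{\mathbf t}^2v].$$

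Set $r=2s+3$ and $s_0=14000$.

**Lemma 4.** *For every $s$ and all sufficiently large $k$, there are Hamiltonian maps $X_1,\dots,X_s$ with the following properties.*

**(G1)** *For $t\ne0$, the kernels of $X(t)$ and $1+X(t)$ have dimension at most $r$. So does the kernel of $X(t)^2-X(t')^2$, for linearly independent $t,t'$.*

**(G2)** *Take $n\in\{1,2\}$ ports with any signs, and an isotropic $K\subseteq V^n$ with $\dim K\ge kn-k/2$. There is $Z\subseteq\mathbb F^s$ with $|Z|\le3^{s_0}$ such that any non-zero labels with $\operatorname{rk}\omega_{\mathbf t}|_K\le k/80$ satisfy one of the following:*

- *all the labels lie in $Z$;*
- *$n=2$, the signs are opposite, and $t_1=\pm t_2$.*

The proof is in Appendix A. We call such maps *generic*. Both properties are decidable, so generic maps can be found by exhaustive search. They are assumed generic from now on.

### 4.2 From product states to Lagrangian subspaces

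**Lemma 5 (Inverse theorem).** *There is an absolute constant $C$ with the following property. If a unit vector $a$ satisfies $\sum_u|\chi_a(u)|^4\ge\gamma d$ with $\gamma>0$, and $\vartheta=(\gamma/2)^C$, then some code projector has $\|\Pi a\|^2\ge\vartheta$ and $\operatorname{rk}\Pi\le\vartheta^{-3}$.*

The proof is in Appendix B. Put $C_s=8s+16rC(8s+2r+1)$, which does not depend on $k$. For a Lagrangian $L\subseteq V^n$, let

$$\mathcal A_L=\{\mathbf t\in(\mathbb F^s\setminus\{0\})^n:\ \operatorname{rk}\omega_{\mathbf t}|_L\le C_sn\}.$$

**Proposition 6.** *Let $n\ge1$ and $\mathcal C=-\mathcal C\subseteq(\mathbb F^s\setminus\{0\})^n$. For all unit vectors $a$ of Alice and $b$ of Bob,*

$$\Big|\sum_{\mathbf t\in\mathcal C}\langle ab|U_{\mathbf t}|ab\rangle\Big|\le3^n\max_L\max\{1,|\mathcal C\cap\mathcal A_L|\}.$$

*Proof.* The operator $G=\sum_{\mathbf t\in\mathcal C}U_{\mathbf t}$ is Hermitian. Let $a,b$ maximise the left side, with value $\mu$. We may assume $\mu\geq1$. By maximality, $a$ is an eigenvector of $\langle b|G|b\rangle$ with eigenvalue $\pm\mu$. Write $d=3^{kn}$.

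*Step 1: choosing a code.* Some $\mathbf t\in\mathcal C$ has $|\langle ab|U_{\mathbf t}|ab\rangle|\ge3^{-sn}$. Let $\tau$ be Alice's marginal of $U_{\mathbf t}|ab\rangle$, and $X=X_{\mathbf t}$. By (3),

$$3^{-4sn}\le\operatorname{Tr}\tau^2=\frac1d\sum_u|\chi_a(u+Xu)|^2\,|\langle b|\overline W_{Xu}|b\rangle|^2\le3^{rn}\Big(\frac1d\sum_u|\chi_a(u)|^4\Big)^{1/2}.$$

The last step uses Cauchy–Schwarz, (G1), and $\sum_u|\langle b|\overline W_u|b\rangle|^4\le d$. So Lemma 5 applies with $\gamma=3^{-(8s+2r)n}$.

Among all code projectors of all isotropic subspaces, let $\Pi$ maximise

$$\|\Pi a\|\,(\operatorname{rk}\Pi)^{-1/(8r)},$$

and let $K$ be its subspace. The maximum is at least $\vartheta$ by Lemma 5. Hence

$$kn-\dim K=\log\operatorname{rk}\Pi\le8rC(8s+2r+1)n.\tag{4}$$

*Step 2: bounding one term.* Now take any $\mathbf t\in\mathcal C$, write $X=X_{\mathbf t}$, and let $\operatorname{rk}\omega_{\mathbf t}|_K=2g$. We claim that

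$$\|(\Pi\otimes1)U_{\mathbf t}|ab\rangle\|\le3^{n/8-g/4}\|\Pi a\|.\tag{5}$$

Write $K=K_0\oplus K_1$, where $K_0$ is the radical of $\omega_{\mathbf t}|_K$. By (3), $U_{\mathbf t}^\dagger(\Pi\otimes1)U_{\mathbf t}=Q_0Q_1$, with commuting projectors

$$Q_j=|K_j|^{-1}\sum_{u\in K_j}\zeta^{\xi(u)}W_{u+Xu}\otimes\overline W_{Xu}.$$

On $K$ we have $[u+Xu,v+Xv]=[Xu,Xv]=\omega_{\mathbf t}(u,v)$. In particular, $K'=(1+X)K_0$ is isotropic. Let $\Pi'_c$ be its code projectors. Then

$$Q_0=\sum_c\Pi'_c\otimes\Pi''_c,$$

where the $\Pi''_c$ are isotypic projectors of the representation $u\mapsto\overline W_{Xu}$ of $K_0$. They belong to distinct characters, so they are mutually orthogonal. Both $\Pi'_c\otimes1$ and $1\otimes\Pi''_c$ commute with $Q_1$, because $K_0$ is the radical.

Put $a_c=\Pi'_ca$ and $b_c=\Pi''_cb$. The maps $1+X$ and $X$ send $K_1$ bijectively onto non-degenerate subspaces of size $9^g$. Cauchy–Schwarz and (2) therefore give $\langle a_cb_c|Q_1|a_cb_c\rangle\le3^{-g}\|a_c\|^2\|b_c\|^2$. Summing over $c$,

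$$\langle ab|Q_0Q_1|ab\rangle\le3^{-g}\max_c\|a_c\|^2 .$$

By (G1), $\operatorname{rk}\Pi'_c\le3^{2g+rn}\operatorname{rk}\Pi$. The choice of $\Pi$ then gives $\|a_c\|\le3^{g/4+n/8}\|\Pi a\|$, which proves (5).

*Step 3: summing.* The eigenvector equation gives $\mu\|\Pi a\|^2=|\langle ab|(\Pi\otimes1)G|ab\rangle|$. By (5),

$$\mu\le3^{n/8}\sum_{\mathbf t\in\mathcal C}3^{-g(\mathbf t)/4}.$$

The terms with $g(\mathbf t)>4sn$ sum to at most $1$. Extend $K$ to a Lagrangian $L$. By (4), every other $\mathbf t$ lies in $\mathcal A_L$. Thus $\mu\le3^{n/8}(1+|\mathcal C\cap\mathcal A_L|)$, which suffices. ∎

### 4.3 The matching lemma

The next lemma says that a random element of $\mathcal A_L$ gains substantial entropy on at most about a third of the ports, unless ports come in conjugate pairs.

**Lemma 7 (Matching lemma).** *There is a computable function $k_0(s)$ such that the following holds for $k\ge k_0(s)$. Take $n$ ports, a Lagrangian $L$, and any random element $\mathbf T$ of $\mathcal A_L$. Set*

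$$J=\{i:H(T_i|T_{<i})>s_0+3\}.$$

*Then there is a family $\mathfrak m$ of disjoint pairs of ports with*

$$|J|\le\frac{n+|\mathfrak m|}3+\frac ns .$$

*Each pair $\{i,j\}\in\mathfrak m$ has opposite signs and satisfies $\Pr\{T_i=\pm T_j\}>0$. Moreover, for some $Z$ depending on the pair, with $|Z|\le3^{s_0}$,*

$$\Pr\{T_i=\pm T_j\ \text{ or }\ T_i,T_j\in Z\}\ge1-1/s.\tag{6}$$

*Proof.* Define

$$\eta=\frac{\max\{C_s,r\}}k,\qquad\eta_1=\min_{c\in\mathbb N^+}\{3c\eta+(1-3^{-10s})^c\},\qquad\eta_2=8\sqrt{\eta_1}.$$

These tend to zero as $k\to\infty$. Choose $k_0(s)$ so that $k\geq k_0(s)$ implies

$$4\eta_2+80s(\eta+4\eta_2)\le1/s.\tag{7}$$

For a linear map $Y$ on $V^n$, let $\|Y\|_L=\dim(L+YL)-\dim L$. This is subadditive under sums and under products, is at most $\operatorname{rk}Y$, and is unchanged by adding scalars. Since $L=L^\perp$, we have $\|X_{\mathbf t}^2\|_L=\operatorname{rk}\omega_{\mathbf t}|_L$.

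For $S\subseteq[n]$, let $1_S$ be the projection onto $V^S$. Let $D_S=1+1_S$, which acts as $-1$ on $V^S$. Put

$$\lambda(S)=\|1_S\|_L/k=\|D_S\|_L/k.$$

Then $\lambda(S)\le2|S|$. Also $\lambda(S\triangle S')$, $\lambda(S\cup S')$ and $\lambda(S\setminus S')$ are each at most $\lambda(S)+\lambda(S')$. We seek many sets with small $\lambda$, and then split $L$ along them.

*Step 1: most subsets of $J$ extend to sets with small $\lambda$.* For $\mathbf t,\mathbf t'\in\mathcal A_L$, let $S=\{i:t_i\ne\pm t_i'\}$ and $Y=X_{\mathbf t}^2-X_{\mathbf t'}^2$. By (G1), $YL=Y1_SL$ is a subspace of $V^S$ of dimension at least $\dim1_SL-rn$. Hence

$$\|Y\|_L\ge\dim1_SL-rn-\dim(L\cap V^S)=\|1_S\|_L-rn.$$

It follows that $\lambda(S)\le3\eta n$.

Apply this to independent copies $\mathbf T,\mathbf T'$. For $i\in J$, define the bias

$$\beta_i=\big|\mathbb E\big[(-1)^{1[i\in S]}\,\big|\,T_{<i},T'_{<i}\big]\big|.$$

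With probability at least $1/s$, the conditional law of $T_i$ given $T_{<i}$ has entropy at least $2$. By Fano's inequality, such a law puts mass at least $1/(2s)$ outside its most likely class $\{\pm t\}$. So it gives mass at least $9^{-s}$ to each of two classes.

Some fixed pair of classes has this property with probability at least $27^{-s}$. When it does so for both $T_{<i}$ and $T'_{<i}$, we have $\beta_i\le1-2\cdot81^{-s}$. Therefore $\mathbb E\beta_i\le1-3^{-10s}$.

Let $S^*$ be the symmetric difference of $c$ independent copies of $S$, where $c$ attains the minimum defining $\eta_1$. Then $\lambda(S^*)\le3c\eta n$. Reveal the $2c$ underlying strings coordinate by coordinate. Given the past, the bit $1[i\in S^*]$ has a bias whose mean is $(\mathbb E\beta_i)^c$. Using fresh randomness, couple this bit to one that is fair given the whole past and that differs from it with probability half the bias.

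The fair bits define a uniformly random $R\subseteq J$, with $\mathbb E|(S^*\cap J)\triangle R|\le\frac n2(1-3^{-10s})^c$. Let $S(R)$ minimise $\lambda$ among the sets with $S\cap J=R$. We obtain

$$\mathbb E\lambda(S(R))\le\eta_1n .$$

*Step 2: making the extension linear.* Let $F\subseteq[n]\setminus J$ maximise $\sqrt{\eta_1}|F|-\lambda(F)$. Comparison with the empty set gives $\lambda(F)\le\sqrt{\eta_1}n$. Comparison with $F\cup S$ gives

$$\sqrt{\eta_1}\,|S\setminus F|\le\lambda(S)\qquad\text{for all }S\subseteq[n]\setminus J.$$

Put $\tilde S(R)=S(R)\setminus F$. For independent uniform $R,R'$, the set $S(R)\triangle S(R')\triangle S(R\triangle R')$ avoids $J$, and its mean $\lambda$ is at most $3\eta_1n$. Hence

$$\mathbb E\,|\tilde S(R)\triangle\tilde S(R')\triangle\tilde S(R\triangle R')|\le3\sqrt{\eta_1}n.$$

Apply (F3) to each function $R\mapsto1[j\in\tilde S(R)]$. This gives linear functions $\phi_j$ such that $\phi(R)=\{j:\phi_j(R)=1\}$ satisfies $\mathbb E|\phi(R)\triangle\tilde S(R)|\le3\sqrt{\eta_1}n$. For $j\in J$ we have $\phi_j(R)=1[j\in R]$. Altogether,

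$$\mathbb E\lambda(\phi(R))\le(\eta_1+7\sqrt{\eta_1})n\le\eta_2n.$$

Partition the ports into *blocks* $I$ according to the function $\phi_j$. Each block contains at most one element of $J$.

*Step 3: splitting $L$.* Let $\operatorname{dist}(A,A')=\dim A+\dim A'-2\dim(A\cap A')$ for subspaces $A,A'$, and define

$$\operatorname{cost}(A)=\mathbb E\operatorname{dist}(A,D_{\phi(R)}L).$$

Since $A\mapsto\dim(A\cap A')$ is supermodular, the cost is submodular. The sum of two minimisers is thus a minimiser, and there is a unique largest minimiser $L'$.

The cost is invariant under the group $\{D_{\phi(R)}\}_R$, so $L'$ is invariant too. As the characteristic is odd, $L'$ decomposes into joint eigenspaces: $L'=\bigoplus_IL'_I$ with $L'_I\subseteq V^I$. Moreover,

$$\operatorname{dist}(L',L)=\operatorname{cost}(L')\le\operatorname{cost}(L)=2k\,\mathbb E\lambda(\phi(R))\le2\eta_2kn.$$

*Step 4: examining small blocks.* Let $K_I$ be a maximal isotropic subspace of $L'_I$, so $\dim K_I\le k|I|$. Their direct sum has the largest dimension of any isotropic subspace of $L'$, and $L\cap L'$ is one such subspace. Hence

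$$\sum_I(k|I|-\dim K_I)\le2\eta_2kn.$$

Passing from $L$ to $L\cap L'$ and then to $L'$ also gives

$$\sum_I\operatorname{rk}\omega_{\mathbf T}|_{K_I}\le(\eta+4\eta_2)kn .$$

Call $I$ *defective* if $\dim K_I<k|I|-k/2$, or if $\operatorname{rk}\omega_{\mathbf T}|_{K_I}>k/80$ with probability at least $1/s$. By the last two displays and (7), at most $n/s$ blocks are defective.

Let $I$ be a non-defective block with $|I|\le2$ that contains some $i\in J$. Take $Z$ from (G2) for $K_I$. Since $H(T_i)>s_0+3$, Fano's inequality gives $\Pr\{T_i\notin Z\}>2/s$. So, with positive probability, $T_i\notin Z$ and the rank is at most $k/80$. By (G2), $I=\{i,j\}$ has opposite signs, and $T_i=\pm T_j$ on that event. Property (G2) also gives (6).

Let $\mathfrak m$ consist of these blocks. Every other non-defective block meeting $J$ has at least three ports. Thus $2|\mathfrak m|+3(|J|-|\mathfrak m|-n/s)\le n$, as claimed. ∎

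### 4.4 Proof of the simulation theorem (Theorem 2)

Fix $\mathcal T=(\mathcal G,\mathcal K,f)$. Write each $v\in\mathcal K$ as a reduced word $v_1\cdots v_{|v|}$, and let $\ell=\sum_{v\in\mathcal K}|v|$. Let $\mathcal B$ be the ball of radius $\max_v|v|$ in the free group. Let $m$ be a positive multiple of all denominators of $f$.

**Tiles.** A *tile* is a colouring $\theta:\mathcal B\to\{1,\dots,|\mathcal B|\}$. It *claims* the words

$$\mathrm{Cl}(\theta)=\{v\in\mathcal K:\theta(v)=\theta(1)\}.$$

For each generator $g$, the tile has two ports:

- a positive *outgoing* port, of type $(g,\theta|_{\mathcal B\cap g\mathcal B})$;
- a negative *incoming* port, of type $(g,\theta(g^{-1}\,\cdot)|_{\mathcal B\cap g\mathcal B})$.

We think of an outgoing $g$-port of $x$, joined to an incoming $g$-port of $x'$, as an edge $xg=x'$.

**Labels.** Each port has a private variable $z\in\mathbb F^{9\ell m}$. Each tile has variables $y_{v,j}\in\mathbb F^{2m}$, for $v\in\mathcal K$ and $j\in\mathbb Z_{|v|}$. We force $y_{v,0}=0$ whenever $v\notin\mathrm{Cl}(\theta)$.

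Each $g$-port has one *slot* for every pair $(v,j)$ with $v_j=g^{\pm1}$. The slots are filled as follows.

| | outgoing port | incoming port |
|---|---|---|
| $v_j=g$ | $y_{v,j-1}$ | $y_{v,j}$ |
| $v_j=g^{-1}$ | $y_{v,j}$ | $y_{v,j-1}$ |

Equality of slots along all edges then means that $y_{v,j-1}(x)=y_{v,j}(xv_j)$ for all $x,v,j$.

Reserve disjoint sets of coordinates for the different port types, and let $s$ be the total number of coordinates. Note that $s\geq9\ell m$. The label of a port lists its private variable and its slots in the coordinates of its type, and is zero elsewhere. This defines an injective linear map $(y,z)\mapsto\mathbf t(y,z)$.

**The test.** Find generic maps with $k\ge\max\{k_0(s),2s+r\}$, and set

$$M_\theta=3^{m(f(\mathrm{Cl}(\theta))-2|\mathrm{Cl}(\theta)|)}\sum_{y,z}U_{\mathbf t(y,z)}.$$

The sum is Bell-diagonal, and each of its eigenvalues is a character sum over a vector space. So $M_\theta\ge0$ has rational eigenvalues.

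Index the tiles by distinct vectors over $\mathbb F$, stored in additional qutrits, and put

$$M=\sum_\theta\Big(\sum_j|j+\theta,j\rangle\langle j+\theta,j|\Big)\otimes M_\theta .$$

This operator is Bell-diagonal too. The additional qutrits can be measured and prepared locally, so

$$h(M^{\otimes N})=\max_{\theta_1,\dots,\theta_N}h\Big(\bigotimes_{x=1}^NM_{\theta_x}\Big).$$

With $c=9\ell|\mathcal G|$ and $C_{\mathcal T}=(s_0+6)(2|\mathcal G|+\ell)$, we will show that

$$\big|\Lambda(M)-m(c+\mathrm{val}(\mathcal T))\big|\le C_{\mathcal T}.\tag{8}$$

Taking $m\ge C_{\mathcal T}/\delta$ then proves the theorem.

**Lower bound.** Take an action on $N$ points. Colour the points greedily with $|\mathcal B|$ colours, so that $x$ and $xv$ have different colours whenever $v\in\mathcal B$ and $xv\ne x$. Let $\theta_x(v)$ be the colour of $xv$. Then $\mathrm{Cl}(\theta_x)=\mathrm{Fix}(x)$, and the two ports of each edge have the same type.

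For each edge, Alice prepares $|\Phi\rangle$ between her registers at its two ports, and Bob does likewise. This is a product state between Alice and Bob. Measure outgoing ports in the basis $\Psi_w$ and incoming ports in the basis $\overline\Psi_w$. The two ends of an edge $e$ give the same uniformly random $w_e$, independently over edges.

Let $Q(w)=([X_jw,w])_{j\le s}$, and let $t_e,t'_e$ be the labels at the two ends of $e$. Up to the prefactors, the eigenvalue of $\bigotimes_xM_{\theta_x}$ is

$$\sum_{y,z}\prod_e\zeta^{(t_e-t'_e)\cdot Q(w_e)}.$$

This is non-negative for all values of the vectors $Q(w_e)$.

By (G1) and the Gauss sum formula, $|\mathbb E\,\zeta^{t\cdot Q(w)}|\le3^{r/2-k}\le\frac123^{-s}$ for $t\neq0$. So the law of $Q(w)$ is at least half the uniform law. The expected eigenvalue is therefore at least $2^{-|\mathcal G|N}$ times the number of $(y,z)$ with $t_e=t'_e$ for all $e$.

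These solutions have one free private variable per edge, and one free $y$-variable for each $x$ and $v\in\mathrm{Fix}(x)$. Hence

$$\log h(M^{\otimes N})\ge m\Big(cN+\sum_xf(\mathrm{Fix}(x))\Big)-|\mathcal G|N.$$

Dividing by $N$ and optimising the action gives one half of (8).

**Upper bound.** Fix tiles $\theta_1,\dots,\theta_N$, and abbreviate $\mathrm{Cl}_x=\mathrm{Cl}(\theta_x)$. There are $n_0=2|\mathcal G|N$ ports.

Split the sum over $(y,z)$ into at most $2^{n_0}$ parts, according to which ports have label zero. Each part acts trivially on those ports. On the others it is a sum over a set $\mathcal C=-\mathcal C$ of strings of non-zero labels. Proposition 6 applies, and extends to mixed product states by convexity. Consequently,

$$\log h\Big(\bigotimes_xM_{\theta_x}\Big)\le m\sum_x\big(f(\mathrm{Cl}_x)-2|\mathrm{Cl}_x|\big)+2n_0+H(\mathbf T),\tag{9}$$

where $\mathbf T$ is uniform on the largest of the sets $\mathcal C\cap\mathcal A_L$. If all these sets are empty, (9) holds without the last term and is at most $mN+2n_0$, which suffices.

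Apply Lemma 7 to $\mathbf T$. Matched ports have opposite signs. They also have the same type, because their labels are non-zero and agree up to sign with positive probability. Let $u=n_0-2|\mathfrak m|$ be the number of unmatched ports. Then $|J|\le n_0/2-u/6+n_0/s$.

Now $H(\mathbf T)=H(y)+H(z|y)$, and we bound the two terms separately.

*Private variables.* The pair $(y,z_{<i})$ determines $T_{<i}$. Thus $H(z_i|y,z_{<i})$ is at most $s_0+3$ for $i\notin J$, and at most $9\ell m$ always. This gives

$$H(z|y)\le m\big(cN-\tfrac32\ell u\big)+(s_0+4)n_0.\tag{10}$$

*Slot variables.* Form a graph on the $\ell N$ variables $y_{v,j}(x)$, by joining corresponding slots of matched ports. By (6) and Fano's inequality, either end of an edge has conditional entropy at most $s_0+3$ given the other.

Call a component *free* if it contains no variable forced to zero, and let $\kappa$ count the free components. Take a spanning tree of each component, rooted at a forced variable when there is one. The chain rule gives

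$$H(y)\le2m\kappa+(s_0+3)\ell N.\tag{11}$$

*Extracting an action.* For each $g$, pair the unmatched outgoing and incoming $g$-ports arbitrarily. This adds $u/2$ edges and defines an action on $\{1,\dots,N\}$. Each new edge adds at most $\ell$ edges to the graph of variables, so $\kappa$ falls by at most $\ell u/2$.

In the completed graph, the free components correspond to the cycles of words $v\in\mathcal K$ all of whose points claim $v$. Such a cycle is either a true fixed point or contains at least two false claims. Therefore

$$2\kappa\le\sum_x\big(2|\mathrm{Cl}_x|-|\mathrm{Cl}_x\setminus\mathrm{Fix}(x)|\big)+\ell u.\tag{12}$$

Next, suppose that the path from $x$ along $v$ uses only edges of $\mathfrak m$. Equality of port types gives

$$\theta_x(v)=\theta_{xv_1}(v_2\cdots v_{|v|})=\dots=\theta_{xv}(1).$$

So in this case $v\in\mathrm{Fix}(x)$ implies $v\in\mathrm{Cl}_x$. At most $\ell u/2$ pairs $(x,v)$ have a path that uses a new edge. Hence $\mathrm{Fix}(x)\subseteq\mathrm{Cl}_x$ for all but at most $\ell u/2$ points. Since $0\le f\le1$,

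$$\sum_x\big(f(\mathrm{Cl}_x)-|\mathrm{Cl}_x\setminus\mathrm{Fix}(x)|\big)\le\sum_xf(\mathrm{Fix}(x))+\frac{\ell u}2\le N\,\mathrm{val}(\mathcal T)+\frac{\ell u}2.\tag{13}$$

Combine (9)–(13). The terms in $u$ cancel, leaving

$$\log h(M^{\otimes N})\le Nm(c+\mathrm{val}(\mathcal T))+NC_{\mathcal T}.$$

This completes the proof of (8). ∎

### 4.5 Proof of Theorem 1

Suppose an oracle approximates $E_R^\infty(\rho_p)$ within a fixed additive error. We have $\rho_p^{\otimes j}=\rho_{p^{\otimes j}}$ and $E_R^\infty(\rho^{\otimes j})=jE_R^\infty(\rho)$. So the oracle yields approximations of any prescribed accuracy.

By (F4), the function optimised in Lemma 3 has a computable modulus of continuity on its simplex. Evaluating it on a finite rational grid approximates $\Lambda(M)$. Theorem 2 then approximates $\mathrm{val}(\mathcal T)$, and (F1) decides the halting problem.

Conversely, each $E_R(\rho^{\otimes n})$ is computable to any accuracy. One minimises over a finite net of separable states, each mixed with a little white noise. The inequality $E_R^\infty(\rho)<c$ is therefore semi-decidable for rational $c$. A halting oracle decides it, and so approximates $E_R^\infty(\rho)$. ∎

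## 5. Applications

### 5.1 Entanglement testing and manipulation

**Corollary 8.** *None of the following can be approximated by an algorithm to within a fixed additive error:*

*(a) the Stein exponent of entanglement testing;*

*(b) the distillable entanglement under non-entangling operations;*

*(c) the distillable entanglement and the entanglement cost under asymptotically non-entangling operations.*

*Proof.* Each equals $E_R^\infty$, up to the choice of units [2–5]. ∎

### 5.2 Convergence of the regularisation

**Corollary 9.** *(a) For every computable $N:\mathbb N^+\to\mathbb N^+$, there is a rational Bell-diagonal state $\rho$, on some number $\nu$ of qutrits per party, such that*

$$\tfrac1nE_R(\rho^{\otimes n})\ge E_R^\infty(\rho)+1\qquad\text{for all }n\le N(\nu).$$

*(b) No uniformly computable sequence of lower bounds converges to $E_R^\infty$ on all rational Bell-diagonal states.*

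*Proof.* If (a) failed, the computable number $\min_{n\le N(\nu)}\frac1nE_R(\rho^{\otimes n})$ would always be within $1$ of $E_R^\infty(\rho)$. If (b) failed, we could enumerate the lower bounds alongside the upper bounds $\frac1nE_R(\rho^{\otimes n})$ until they nearly met. Either outcome contradicts Theorem 1. ∎

### 5.3 Classical composite hypothesis testing

Let $\mathcal F_n$ be the set of distributions $q$ on $(\mathbb F^{2\nu})^n$ for which $\rho_q$ is separable. These sets satisfy all five Brandão–Plenio axioms as listed in [1]. Membership of a rational $q$ is decidable, by quantifier elimination over the reals.

**Corollary 10.** *No algorithm, given $\nu$ and a rational $p$, approximates the classical Stein exponent of $p^{\otimes n}$ against $(\mathcal F_n)_n$ to within a fixed additive error.*

*Proof.* By [1], the exponent is $\lim_n\frac1nD(p^{\otimes n}\|\mathcal F_n)$. Dephasing in the Bell basis shows that this equals $E_R^\infty(\rho_p)$. ∎

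Thus the regularised formula of [1] cannot in general be replaced by any computable expression, even when the null hypothesis is simple and i.i.d.

## Appendix A. Existence of generic gates (Lemma 4)

Choose the symmetric forms $[X_j\,\cdot,\cdot]$ independently and uniformly. For linearly independent labels, the maps $X(t)$ are then independent and uniform.

**Property (G1).** For a uniform Hamiltonian $X$ and $z\ne0$, the vector $Xz$ is uniform. So $\mathbb E|\ker X|\le2$ and $\mathbb E|\ker(1+X)|\le2$.

Given $Xz\notin\mathbb Fz$, the vector $X^2z$ is uniform on an affine hyperplane. Hence $X^2z$ takes any given value with probability at most $2\cdot3^{1-2k}$. For an independent $X'$, it follows that $\mathbb E|\ker(X^2-X'^2)|\le7$.

There are at most $3\cdot9^s$ maps to consider. By Markov's inequality, (G1) fails with probability at most $3\cdot9^s\cdot7\cdot3^{-r-1}=7/27$.

**Property (G2).** Assume $k\ge80$ and $k/2-r>k/80$. Let $\alpha,\beta:K\to V$ be the coordinate projections, with $\beta=0$ if $n=1$.

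*The paired case.* Suppose $n=2$, the signs are opposite, and $\alpha+\beta$ or $\alpha-\beta$ has a kernel of dimension at least $5k/4$. That kernel is $\{(v,\mp v):v\in V'\}$ for some $V'\subseteq V$. On it, $\omega_{\mathbf t}$ equals $\pm[v,(X(t_1)^2-X(t_2)^2)v']$. If $t_1\ne\pm t_2$, then (G1) shows that this form has rank at least $2k-r-3k/2>k/80$. So $Z=\emptyset$ works.

*The remaining cases.* Put $q=\lfloor k/16\rfloor\ge k/20$. We claim there are $e_1,\dots,e_{2q}\in K$ whose images $\alpha e_i$ are linearly independent modulo the span of the $\beta e_i$. This is clear for $n=1$.

For $n=2$, each of $\alpha$, $\beta$, $\alpha+\beta$, $\alpha-\beta$ has a kernel of dimension at most $5k/4$. For $\alpha$ and $\beta$, the kernel is an isotropic subspace of one copy of $V$. For $\alpha\pm\beta$ with equal signs, isotropy reads $2[v,v']=0$, so again the dimension is at most $k$. With opposite signs, the bound holds because we are not in the paired case. All four maps therefore have rank at least $k/4$.

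Choose the $e_i$ successively. The span of the previous images $\alpha e_i,\beta e_i$ has dimension at most $4q-2$. Its preimage under each of the four maps has codimension at least $2$, so together these preimages cover at most $4/9$ of $K$. Pick the next vector outside them. All the $\alpha e_i,\beta e_i$ are then linearly independent, which proves the claim.

Let $F$ be the span of all the $\alpha e_i$ and $\beta e_i$, so $\dim F\le k/4$. Extend these vectors (omitting zeros) to a basis of $V$. Condition on all entries of the forms $[X_j\,\cdot,\cdot]$ except those pairing some $\alpha e_i$ with a basis vector outside $F$. This fixes every $X_j\beta e_i$.

Fix $s_0$ label strings $\mathbf t^{(l)}$ whose first entries $t_1^{(l)}$ are linearly independent. The vectors $x_{l,i}=X(t_1^{(l)})\alpha e_i$ are conditionally independent, and each is uniform on a coset of $F^\perp$. The symplectic form has rank at least $k$ on $F^\perp$.

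Consider the $q\times q$ matrix $G_l=([x_{l,i},x_{l,q+j}])_{i,j\le q}$. For any $q\times q$ matrix $A$, the phase $\sum_{ij}A_{ij}(G_l)_{ij}$ is a bilinear form of rank at least $k\operatorname{rk}A$ in the random parts, plus affine terms. Its character therefore has mean at most $3^{-k\operatorname{rk}A}$ in modulus. There are at most $3^{2qj}$ matrices of rank at most $j$. Fourier inversion gives, for every $G$,

$$\Pr\{G_l=G\}\le3^{-q^2}\sum_{j\ge0}3^{(2q-k)j}\le2\cdot3^{-q^2}.$$

If $\operatorname{rk}\omega_{\mathbf t^{(l)}}|_K\le k/80\le q/4$, then $G_l$ differs from a fixed matrix by one of rank at most $q/4$. This has probability at most $2\cdot3^{-q^2/2}\le2\cdot3^{-k^2/800}$, independently for each $l$.

There are at most $3^{16k^2}$ subspaces $K$ for each choice of signs, and at most $9^{ss_0}$ choices of label strings. Since $s_0/800>16$, the union bound tends to zero as $k\to\infty$. The same argument applies with the two ports exchanged.

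So with probability tending to one, for every such $K$ and each port, the labels occurring in low-rank strings span a space of dimension less than $s_0$. Let $Z$ be the union of these at most two spans. Then (G1) and (G2) hold together with positive probability. ∎

## Appendix B. Proof of the inverse theorem (Lemma 5)

Put $\psi(u)=|\chi_a(u)|^2\le1$ and $S=\{u:\psi(u)\ge\gamma/2\}$. From $\sum\psi=d$ and $\sum\psi^2\ge\gamma d$ we get

$$\gamma d/2\le|S|\le2d/\gamma.$$

The unit vectors $e_u=W_ua\otimes\overline{W_ua}$ satisfy $\langle e_u|e_v\rangle=\psi(v-u)$. For any $S'\subseteq S$, projecting $\sum_{u\in S'}e_u$ onto $e_0$ gives

$$\sum_{u,v\in S'}\psi(v-u)\ge|S'|^2\gamma^2/4.\tag{14}$$

Let $\mathcal E$ be the number of additive quadruples in $S$. For $S'=S$, Cauchy–Schwarz bounds the left side of (14) by $\sqrt{\mathcal Ed}$. Hence $\mathcal E\ge(\gamma/2)^5|S|^3$.

By (F2), some coset of a subspace $H$ with $|H|\le|S|$ contains a subset $S'\subseteq S$ of size at least $(\gamma/2)^{5C_0}|S|$. For this subset, the left side of (14) is at most $|S'|\sum_{u\in H}\psi(u)$. Taking an integer $C\geq5C_0+3$ and $\vartheta=(\gamma/2)^C$, we obtain

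$$\sum_{u\in H}\psi(u)\ge\vartheta d,\qquad|H|\le d/\vartheta.$$

Let $K$ be the radical of $H$, with $|H|=9^g|K|$. A maximal isotropic subspace of $H$ has size $3^g|K|\le d$. So (2) gives a code projector of $K$ with $\|\Pi a\|^2\ge\vartheta$, and also $3^g|K|\ge\vartheta d$. Finally, $|K|=(3^g|K|)^2/|H|\ge\vartheta^3d$, that is, $\operatorname{rk}\Pi\le\vartheta^{-3}$. ∎
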